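\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.75cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{assum}[thmx]{Assumption}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\pa}{\partial}
\newcommand{\vep}{\varepsilon}
\newcommand{\vph}{\varphi}
\newcommand{\cT}{\mathcal T}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cV}{\mathcal V}
\newcommand{\sd}{\mathsf d}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\Weyl}{\mathrm{Weyl}}
\numberwithin{equation}{section}
\allowdisplaybreaks

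\begin{document}
\title{Compactness and sharp relaxation time for the Yamabe flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(M,g)$ be a closed manifold of dimension $3\le N\le24$ that has positive Yamabe invariant and is not conformal to the round sphere. We prove an a priori estimate for the Yamabe flow on $(M,g)$ whose constants depend on $(M,g)$ alone. No bound on the energy or on the number of bubbles, no non-degeneracy, and no condition on the Weyl tensor is imposed. For the flow normalized by its extinction time, the conformal factor never exceeds a fixed multiple of its initial maximum $A$, and after a time $C\cT(A)\lesssim A^2$ it stays in a fixed compact set of smooth positive functions. The function $\cT$ is explicit, is determined by $N$ and the vanishing order of the Weyl tensor, and is optimal on every such manifold.

For stationary flows this is the compactness theorem of Khuri, Marques, and Schoen, so the range of dimensions is optimal too. The estimate holds in all dimensions if the Weyl tensor vanishes everywhere or nowhere. The proof rests on a parabolic Liouville theorem without an energy hypothesis and on a quantitative stability estimate near a bubble in a weighted $L^1$-norm.
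\end{abstract}
\maketitle

\section{Introduction}

\subsection{Motivations}
Let $(M,g)$ be a smooth, closed, connected Riemannian manifold of dimension $N\ge3$. We write
\[
m=\tfrac{N-2}2,\qquad p=\tfrac{N+2}{N-2},\qquad \nu=1-\tfrac1p,\qquad \kappa_N=\tfrac{N-2}{4(N-1)},\qquad L=-\Delta_g+\kappa_NR_g,
\]
and assume that $Y:=\inf Q>0$, where $Q(u)=\|u\|_{p+1}^{-2}\int_MuLu$. Positive solutions of the Yamabe equation
\begin{equation}\label{yam}
Lu=u^p\quad\text{on }M
\end{equation}
correspond to conformal metrics of constant scalar curvature.

Two theorems describe the global structure of this problem. Khuri, Marques, and Schoen \cite{KMS} proved that the solutions of \eqref{yam} form a compact set if $N\le24$ and $M$ is not conformally the sphere. This fails for $N\ge25$ \cite{Br3,BM}. Brendle \cite{Br1,Br2}, after Ye \cite{Ye} and Schwetlick and Struwe \cite{SS}, proved that every trajectory of the Yamabe flow converges. Both theorems use the positive mass theorem. The first is an a priori estimate, but it concerns exact solutions only. The second covers all initial metrics, but its proof treats one trajectory at a time. It does not say how far a metric can concentrate along the flow, or how long a concentration can last.

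Quantitative versions of Struwe's decomposition \cite{St} were developed partly with such questions in mind. On the sphere they are due to Ciraolo, Figalli, and Maggi \cite{CFM}, Figalli and Glaudo \cite{FG}, and Deng, Sun, and Wei \cite{DSW}. Chen and Kim \cite{CK} obtained sharp estimates on other manifolds, for several bubbles if $N\le5$ and for one bubble if $N\ge6$, under generic assumptions. They showed in particular that a single bubble of scale $\delta$ forces a residual in \eqref{yam} of size at least $\delta^{N-2}$, $\delta^4|\log\delta|$, or $\delta^4$, according to the geometry. This suggests that the flow should dissolve bubbles at a definite speed. However, estimates in $H^1(M)$ are tied to a bound on the energy, and they do not by themselves control the smallest bubble, which determines the maximum of the solution.

In this paper we answer both questions for all initial data, in the full range $N\le24$.

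\subsection{The normalized flow}\label{ss:flow}
A \emph{normalized flow} is a smooth positive solution of
\begin{equation}\label{flow}
\pa_tu^p=-Lu+u^p\quad\text{on }M\times[0,\infty),\qquad \sup_{t\ge0}\|u(t)\|_{p+1}<\infty .
\end{equation}
The value of the supremum will never enter a constant. Equation \eqref{flow} is Hamilton's flow rescaled about its extinction time, and every Yamabe flow can be put in this form. Indeed, let $\tilde u$ solve the volume-preserving flow
\begin{equation}\label{vflow}
\pa_s\tilde u^p=-L\tilde u+Q(\tilde u)\tilde u^p,\qquad \|\tilde u\|_{p+1}=1 .
\end{equation}
It exists for all $s\ge0$, and $q(s)=Q(\tilde u(s))$ is nonincreasing \cite{Ye,Br1}. Define
\begin{equation}\label{change}
\frac1{X(s)}=\nu\int_s^\infty e^{-\nu\int_s^{s'}q}\,ds',\qquad u=X^{m/2}\tilde u,\qquad t=\int_0^sX .
\end{equation}
Then $Y\le X\le q(0)$, and differentiation shows that $u$ solves \eqref{flow}. In particular, every smooth positive function has a constant multiple that generates a normalized flow.

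\subsection{Main results}
Our hypothesis on the manifold is the following.
\begin{assum}\label{assum}
We have $Y>0$, the manifold $(M,g)$ is not conformally equivalent to $\Sp^N$, and one of the following holds: (i) $N\le24$; (ii) $\Weyl_g\equiv0$; (iii) $\Weyl_g$ vanishes nowhere.
\end{assum}
Let $\omega\in\{0,1,\dots,\infty\}$ be the largest order to which $\Weyl_g$ vanishes at a point of $M$. Thus $\omega=0$ in case (iii), and $\omega=\infty$ in case (ii), which includes $N=3$. For $A>0$ set
\begin{equation}\label{T}
\cT(A)=\begin{cases}
A^{\frac{4\omega+8}{N-2}}&\text{if }2\omega<N-6,\\
A^2/\log(e+A)&\text{if }2\omega=N-6,\\
A^2&\text{if }2\omega>N-6.
\end{cases}
\end{equation}

\begin{thm}\label{main}
Under Assumption \ref{assum}, there is $C>0$, depending only on $(M,g)$, with the following property. For every normalized flow $u$ and every $t\ge0$, either $\|u(t)\|_\infty\le C$ or
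\begin{equation}\label{mainest}
\cT\big(\|u(t)\|_\infty\big)+t\le C\,\cT\big(\|u(0)\|_\infty\big).
\end{equation}
\end{thm}

The time scale in \eqref{mainest} is attained on every manifold covered by the theorem.

\begin{thm}\label{opt}
Under Assumption \ref{assum}, there is $C>0$ such that for each large $A$ some normalized flow satisfies $C^{-1}A\le\|u(t)\|_\infty\le CA$ for all $0\le t\le C^{-1}\cT(A)$.
\end{thm}

We can dispense with energy bounds because of a parabolic counterpart of the theorem of Caffarelli, Gidas, and Spruck \cite{CGS}. Recall that the positive solutions of $-\Delta v=v^p$ in $\R^N$ are the bubbles
\[
U_{\delta,\sigma}(y)=\alpha_N\Big(\frac{\delta}{\delta^2+|y-\sigma|^2}\Big)^m,\qquad\alpha_N=(N(N-2))^{m/2}.
\]

\begin{thm}\label{liou}
Let $N\ge3$, and let $v\not\equiv0$ be a continuous nonnegative distributional solution of $\pa_tv^p=\Delta v+v^p$ in $\R^N\times\R$. Assume that $v$ is bounded on $\R^N\times(-\infty,0]$, that $e^{-t/p}v$ is nonincreasing in $t$, and that
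\begin{equation}\label{growth}
\sup_{x,r,t}\ r^{-m}\int_{B_r(x)}v(y,t)^p\,dy<\infty .
\end{equation}
Then $v=(1-\beta e^{\nu t})_+^{m/2}\,U_{\delta,\sigma}$ for some $\beta\ge0$, $\delta>0$, and $\sigma\in\R^N$.
\end{thm}

The last two hypotheses hold automatically for blow-up limits of normalized flows. Theorem \ref{main} has the following consequences.

\begin{cor}\label{cor}
Under Assumption \ref{assum}, every normalized flow has the following properties, where $A=\|u(0)\|_\infty$ and the constants depend only on $(M,g)$ and their subscripts.

\noindent\textup{(1)} We have $\|u(t)\|_\infty\le CA$ for all $t\ge0$. For $t\ge C\cT(A)$ and all $l\ge0$,
\begin{equation}\label{absorb}
C^{-1}\le u(t)\le C\qquad\text{and}\qquad\|u(t)\|_{C^l(M)}\le C_l .
\end{equation}

\noindent\textup{(2)} For $\vep>0$, the set of times at which $u(t)$ has $C^2$-distance at least $\vep$ from the positive solutions of \eqref{yam} has measure at most $C\cT(A)+C_\vep$.

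\noindent Moreover, a solution $\tilde u(s)$ of \eqref{vflow} obeys the bounds \eqref{absorb} for $s\ge C\cT\big(Q(\tilde u(0))^{m/2}\|\tilde u(0)\|_\infty\big)$.
\end{cor}

\begin{rmk}
(1) For a stationary flow, letting $t\to\infty$ in Theorem \ref{main} gives the compactness theorem of \cite{KMS} for \eqref{yam}. By \cite{Br3,BM}, Theorem \ref{main} therefore fails for some metric in each dimension $N\ge25$, whatever function is used in place of $\cT$.

(2) The proof uses two deep results, stated in Subsection \ref{ss:force}: the positivity of the quadratic form of \cite{KMS}, and the positive mass theorem. It does not use the compactness theorem itself, Struwe's decomposition, or Brendle's theorem.

(3) We do not treat manifolds of dimension $N\ge25$ whose Weyl tensor vanishes somewhere but not everywhere. We also do not address the static $H^1$-estimate for several bubbles left open in \cite{CK}.
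\end{rmk}

\subsection{Related results}
On locally conformally flat manifolds, Ye \cite{Ye} proved a Harnack inequality, with a constant depending on the initial metric, by Alexandrov reflection. Reflections were also applied to this flow in \cite{dPS,JX}. The final rate of convergence of a single trajectory was studied by Carlotto, Chodosh, and Rubinstein \cite{CCR}. For fast diffusion in $\R^N$, in a different range of exponents, threshold times uniform in the data were found by Bonforte, Dolbeault, Nazaret, and Simonov \cite{BDNS}. Kim and Musso \cite{KM} showed that small perturbations of the Yamabe flow can blow up in infinite time. On the sphere, ancient bubble towers were constructed in \cite{DdPS}, and Chen, Kim, and Musso \cite{CKM} recently proved soliton resolution and classification results for ancient flows of bounded energy. To our knowledge, an estimate such as \eqref{mainest} was not known even for $N=3$.

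\subsection{Novelty of the proof}
(1) We never decompose $u$ into bubbles. We follow one bubble of nearly minimal scale backward in time, and Theorem \ref{liou} guarantees that it cannot be lost.

(2) Theorem \ref{liou} is proved with the moving spheres of Li and Zhu \cite{LZ}, a version for ancient solutions of the narrow domain principle \cite{BN}, and a sign-counting argument in the spirit of \cite{Ma}. The last of these prevents a second bubble from arriving from infinity.

(3) The remainder $\rho=u-W$ about a bubble-like function $W$ may contain arbitrarily many bubbles, so it is not small in $H^1(M)$. We use a weighted $L^1$-norm instead. By convexity, $u^p-W^p-pW^{p-1}\rho\ge0$. We show that this term controls the remainder after integration in time, and that it can only increase the scale of the bubble. In the elliptic setting, convexity was combined with an $L^1$-estimate near the bubble by Han, Jiang, Wang, Xiong, and Zhang \cite{HJWXZ}. As in \cite{CKM}, our orthogonality conditions are imposed on $u^p$.

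(4) The geometry enters through the drift of a single bubble, which we estimate from both sides, uniformly in its center. The expansion follows the method of \cite{KMS}. The result extends the projections of the error computed in \cite{CK} to points where the Weyl tensor vanishes to any order.

\subsection{Structure of the paper}
Section \ref{s:liou} studies blow-up limits and proves Theorem \ref{liou}. Section \ref{s:bubble} constructs the bubble-like functions and estimates their drift. Theorem \ref{main}, Theorem \ref{opt}, and Corollary \ref{cor} are proved in Sections \ref{s:main}, \ref{s:opt}, and \ref{s:cor}. Appendix \ref{app} contains three auxiliary lemmas.

\subsection{Conventions}
\begin{itemize}
\item[-] After a conformal change, which multiplies $u$ by a fixed positive function, we assume $R_g>0$. We write $G=L^{-1}$. Its kernel satisfies $G(x,x')\simeq d_g(x,x')^{2-N}$.
\item[-] The symbols $\lesssim$ and $\simeq$ hide constants that do not depend on the flow, the time, or the parameters of a bubble. We pass to subsequences freely and often omit their index.
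\item[-] We put $U=U_{1,0}$, $\cD_0=-(m+y\cdot\nabla)$, $\cD_k=-\pa_k$, and $Z^k=\cD_kU$. The decaying solutions of $\Delta\vph+pU^{p-1}\vph=0$ are spanned by $Z^0,\dots,Z^N$; see \cite{BE}. We have $p\int U^{p-1}Z^jZ^k=\mathfrak a\,\delta_{jk}$ with $\mathfrak a>0$.
\item[-] $\mathcal S$ is the round sphere $(\R^N\cup\{\infty\},U^{p-1}|dy|^2)$. Its conformal Laplacian is $1-\Delta_{\mathcal S}$. The first two eigenvalues of this operator are $1$ and $p$, with eigenfunctions $1$ and $Z^k/U$.
\item[-] We write $\cM(t)=\|u(t)\|_\infty$ and $\Phi(\delta)=1/\cT(\delta^{-m})$. With $\gamma=\min\{1,4/m\}$,
\begin{equation}\label{Tgrowth}
K^\gamma\cT(A)\le\cT(KA)\le K^2\cT(A)\qquad\text{for }K\ge1 .
\end{equation}
\end{itemize}

\section{Blow-up limits of the flow}\label{s:liou}
In this section $N\ge3$ is arbitrary.

\subsection{Preliminary estimates}
Parts (2) and (4) of the next lemma use the classical arguments of B\'enilan and Crandall \cite{BC} and of Kaplan \cite{Ka}.

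\begin{lemma}\label{basic}
A normalized flow satisfies the following for all $t,s,r>0$ and $x\in M$:
\begin{align*}
&\textup{(1)}\ \ \cM(t+s)\le e^{s/p}\cM(t),
&&\textup{(2)}\ \ p\,\pa_tu\le(1-e^{-\nu t})^{-1}u,\\
&\textup{(3)}\ \ \|u(t)\|_{p+1}^{p-1}\ge Y,
&&\textup{(4)}\ \ \int_{B_r(x)}u(t)^p\lesssim r^m .
\end{align*}
\end{lemma}
\begin{proof}
Part (1) is the maximum principle.

For (2), write $u=e^{t/p}w(\tau)$ with $\tau=(1-e^{-\nu t})/\nu$, so that $\pa_\tau w^p=-Lw$. For $\lambda>1$, the function $\lambda^{-m/2}w(\lambda\tau)$ is a solution with smaller initial data, so it stays below $w$. Differentiating at $\lambda=1$ gives $\tau\pa_\tau w\le\frac m2w$, which is (2).

The function $X=\|u\|_{p+1}^{p-1}$ satisfies $X'=\nu(X-Q(u))\le\nu(X-Y)$. Since it stays positive, (3) follows.

For (4), let $\vph$ be a high power of a cutoff function adapted to $B_r(x)\subset B_{2r}(x)$, so that $|L\vph|\lesssim r^{-2}\vph^{1/p}$. By H\"older's inequality, $F=\int u^p\vph$ satisfies $F'\ge F-Cr^{m\nu}F^{1/p}$, that is, $(F^\nu)'\ge\nu(F^\nu-Cr^{m\nu})$. Since $F$ is bounded, $F^\nu\le Cr^{m\nu}$ at all times.
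\end{proof}

For $a=(\delta,\xi)$, the \emph{rescaling of $u$ at $(a,t_0)$} is the function $(y,t)\mapsto\delta^mu(\exp_\xi(\delta y),t_0+t)$.

\begin{lemma}\label{blowup}
Let $u_n$ be normalized flows, $a_n=(\delta_n,\xi_n)$ with $\delta_n\to0$, and $t_n\ge T_n\to\infty$. Suppose that $u_n\lesssim\delta_n^{-m}$ on $M\times[t_n-T_n,t_n]$. Then a subsequence of the rescalings at $(a_n,t_n)$ converges locally uniformly on $\R^N\times\R$, and smoothly where the limit is positive. The limit is zero or satisfies the hypotheses of Theorem \ref{liou}.
\end{lemma}
\begin{proof}
By Lemma \ref{basic}(1), the rescalings are bounded on bounded time intervals. Bounded nonnegative weak solutions of $\pa_\tau w=\operatorname{div}(\mathsf A\nabla w^{1/p})$, with $\mathsf A$ uniformly elliptic, satisfy interior H\"older estimates \cite[Appendix B]{DGV}. Locally our equation has this form, after the substitution used for Lemma \ref{basic}(2), a conformal change to a scalar-flat metric, and a choice of coordinates with unit volume density. This gives locally uniform convergence. Where the limit is positive, the equation is uniformly parabolic and Schauder estimates apply. Parts (2) and (4) of Lemma \ref{basic} pass to the limit.
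\end{proof}

\subsection{Proof of Theorem \ref{liou}}
Since $e^{-t}v^p$ is nonincreasing, $\Delta v=\pa_tv^p-v^p\le0$. So each $v(\cdot,t)$ is superharmonic, and there is $T_*\le\infty$ such that $v$ is positive and smooth for $t<T_*$ and vanishes for $t\ge T_*$. We may assume $T_*>0$.

Let $\alpha(v)$ be the set of locally uniform limits of $v(\cdot,t_k+\cdot)$ with $t_k\to-\infty$. As in Lemma \ref{blowup}, every such sequence has a convergent subsequence. The set $\alpha(v)$ is closed and invariant under time translation, and its nonzero elements satisfy the hypotheses of the theorem.

For a ball $B=B_\mu(x)$, let $y^*$ be the inversion of $y$ in $\pa B$, and let
\[
v^B(y,t)=(\mu/|y-x|)^{2m}v(y^*,t).
\]
This function solves the same equation for $y\ne x$. We call $v$ \emph{$B$-ordered} at time $t$ if $v\le v^B$ in $B\setminus\{x\}$. Put $z=(v-v^B)_+$ and $w=(v^p-(v^B)^p)_+$. Kato's inequality gives, for $t<T_*$,
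\begin{equation}\label{kato}
\frac d{dt}\int_Bw\vph\le\int_B(z\Delta\vph+w\vph)\qquad\text{for }0\le\vph\in C^2(\overline B).
\end{equation}
Here we used that $z=0$ on $\pa B$. The point $x$ is removed by a cutoff, because $z$ is bounded and $N\ge3$. We record three facts.

\smallskip
\noindent(a) \emph{Ordering persists forward in time.} Take $\vph=1$ in \eqref{kato}.

\smallskip
\noindent(b) \emph{Let $t_0\le0$. If $\vph>0$ and $\Delta\vph+2pv^{p-1}\vph\le0$ on $\{z>0,\ t\le t_0\}$, then $v$ is $B$-ordered at all times.} Indeed $w\le pv^{p-1}z$, so $\frac d{dt}\int w\vph\le-\int w\vph$ for $t\le t_0$. This integral is bounded as $t\to-\infty$, so it vanishes.

\smallskip
\noindent(c) \emph{Suppose that $\hat v\in\alpha(v)$ and that, at $t=0$, the function $\hat v^B-\hat v$ is positive in $B\setminus\{x\}$, has positive lower limit at $x$, and has nonzero normal derivative on $\pa B$. Then $v$ is $B$-ordered at all times.} Choose a small ball $B'$ about $x$ with $\min_{\pa B'}\hat v^B>\max_{\overline{B'}}\hat v$. For large $k$, the ordering holds at time $t_k$ on $B\setminus B'$ by $C^1$-convergence. It holds on $B'\setminus\{x\}$ by the minimum principle for the positive superharmonic function $v^B$. Now use (a).

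\medskip\noindent\textbf{Step 1.} We show that $\alpha(v)$ contains a stationary bubble.

Let $\lambda(x)$ be the supremum of those $\mu_0$ for which $v$ is $B_\mu(x)$-ordered at all times whenever $\mu\le\mu_0$. Fact (b) with $\vph=2-|y-x|^2/\mu^2$ gives $\lambda(x)>0$. Suppose that $\lambda\equiv\infty$. Then $|y-x|^mv(y,t)$ is nondecreasing along every ray from every $x$. Letting $x\to\infty$ shows that $v$ is constant in space, contrary to \eqref{growth}. So we may fix $x$ with $\lambda=\lambda(x)<\infty$.

Let $K=\sup_{t\le0}pv^{p-1}$ and $\Sigma=\{|y-x|<\theta\}\cup\{||y-x|-\lambda|<\theta\}$. For small $\theta,\vep>0$, a Newtonian potential provides $\vph$ with $1\le\vph\le2$ and $-\Delta\vph\ge\vep$ on $B_{\lambda+1}(x)$, and $-\Delta\vph\ge4K$ on $\Sigma$. Choose $\mu_k\downarrow\lambda$ for which the ordering fails. By (b), there are $t_k\le-k$ and $y_k\in B_{\mu_k}(x)\setminus\Sigma$ at which $z>0$ and $4pv^{p-1}>\vep$.

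The corresponding limit $v_1\in\alpha(v)$ is positive for $t\le0$ and is $B$-ordered for $B=B_\lambda(x)$, with equality at an interior point at time $0$. By the strong maximum principle, $v_1=v_1^B$ for $t\le0$. After a translation and a dilation making $B$ the unit ball, $F=v_1/U$ is therefore a smooth, positive, bounded solution of
\[
\pa_tF^p=\Delta_{\mathcal S}F-F+F^p\quad\text{on }\mathcal S\times(-\infty,0].
\]
Its energy $J=\int(\frac12|\nabla F|^2+\frac12F^2-\frac1{p+1}F^{p+1})$ satisfies
\[
J'=-p\int F^{p-1}(\pa_tF)^2,\qquad 2J=\frac{p-1}{p+1}\int F^{p+1}-\frac p{p+1}\frac d{dt}\int F^{p+1}.
\]
So $J$ is monotone with bounded averages over unit intervals, and hence is bounded. It follows that every element of $\alpha(v_1)\subset\alpha(v)$ is stationary. Also $\max F(t)>\frac12$ for very negative $t$, since otherwise comparison with a spatially constant solution would make $F$ vanish before time $0$. By symmetry this maximum is attained in $\overline B$. So the elements of $\alpha(v_1)$ are nonzero, and they are bubbles by \cite{CGS}. After another translation and dilation, we assume that $U\in\alpha(v)$.

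\medskip\noindent\textbf{Step 2.} From now on let $F=v/U$. We show that $F$ is radial and nondecreasing in $r=|y|$, and that $\alpha(v)=\{U\}$.

For $B=B_\mu(x)$, a computation gives
\[
(U/\alpha_N)^{-1/m}-(U^B/\alpha_N)^{-1/m}=(1+|x|^2-\mu^2)\big(1-|y-x|^2/\mu^2\big).
\]
By (c) and continuity, $v$ is $B$-ordered whenever $\mu^2\le1+|x|^2$. If $\mu^2=1+|x|^2$, this says that $F(y)\le F(y^*)$ for $y\in B$. These inversions are exactly the reflections of $\mathcal S$ that move $\infty$. If $|y|<|y'|$, one of them maps $y\in B$ to $y'$. This proves the first claim, which is inherited by $\hat v/U$ for each $\hat v\in\alpha(v)$.

Suppose that some $\hat v/U$ is nonconstant at some time, say $t=0$. By its monotonicity, the strong maximum principle, and Hopf's lemma, the hypotheses of (c) hold for $B_1(0)$. They then hold for $B_\mu(0)$ with some $\mu>1$. So $v$, and therefore $U$, is $B_\mu(0)$-ordered, which is false. Hence $\hat v=A(t)U$, where $(A^p)'=A^p-A$. By \eqref{growth}, $A$ is bounded, so
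\begin{equation}\label{ampl}
A\equiv0\qquad\text{or}\qquad A=(1-\beta e^{\nu t})_+^{m/2}\ \text{ with }\beta\ge0 .
\end{equation}
It remains to exclude $\liminf_{t\to-\infty}F(0,t)<\theta<1$. Take $s_k\to-\infty$ with $v(\cdot,s_k+\cdot)\to U$, and let $t_k$ be the last time before $s_k$ at which $F(0,t_k)=\theta$. Then $s_k-t_k\to\infty$, and the limit along $t_k$ has $A(0)=\theta\le A(1)$. This contradicts \eqref{ampl}. Thus $v\to U$ locally smoothly as $t\to-\infty$.

\medskip\noindent\textbf{Step 3.} Let $\mu>1$, $B=B_\mu(0)$, and $D(r,t)=v-v^B$. We claim that
\begin{equation}\label{pattern}
0<r<r'<\mu,\quad t<T_*,\quad D(r',t)<0\qquad\Longrightarrow\qquad D(r,t)\le0 .
\end{equation}
Fix $t_1<T_*$. Let $\mathcal O$ be the set of $(r,t)$ with $t\le t_1$ such that $D(r',t)<0$ for some $r'\in(r,\mu)$. By the minimum principle, $v^B\ge v(\mu,t)\ge c>0$ in $B\setminus\{0\}$ for $t\le t_1$. Subtracting the equations for $v$ and $v^B$ gives
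\[
p(v^B)^{p-1}\pa_tD=\Delta D+v^p-(v^B)^p-p\big(v^{p-1}-(v^B)^{p-1}\big)\pa_tv .
\]
So on $\{D>0,\ t\le t_1\}$ we have $\mathsf a\,\pa_tD=\Delta D+\mathsf bD$, where $\mathsf a$, $1/\mathsf a$, and $\mathsf b$ are bounded.

Choose $r_1>0$ so small that $\frac12(N-\frac52)r_1^{-2}>\sup\mathsf a+\sup|\mathsf b|$. The function $U-U^B$ is positive in $B$ and has nonzero normal derivative on $\pa B$. By Step 2, there is thus $T$ with $\mathcal O\cap\{t\le-T\}\subset\{r<r_1\}$. Take a smooth $k(t)>0$ such that $k'/k\ge-1$, with equality for $t\le-T-1$, and such that $k'/k$ is a large constant for $t\ge-T$. Then $\psi=k(t)r^{-1/2}$ is a strict supersolution on $\overline{\mathcal O}\cap\{D>0\}$.

Suppose that $\sup_{\mathcal O}D/\psi>0$. Since $\psi\to\infty$ as $r\to0$ or $t\to-\infty$, the supremum is attained at some $(\bar r,\bar t)\in\overline{\mathcal O}$ with $0<\bar r<\mu$. Take a small rectangle $I\times I'$ about this point on which $D>0$. If $(r,t)$ lies in the rectangle, $t\le t_1$, and $(r,t)\notin\mathcal O$, then $D(\cdot,t)\ge0$ on $[r,\mu]$. By the maximum principle this persists at later times in $I'$, so no later point of the rectangle lies in $\mathcal O$. Consequently, every point of the rectangle with $t<\bar t$ lies in $\mathcal O$. So $D/\psi$ has a positive maximum at $(\bar r,\bar t)$ over a backward neighborhood. This is impossible, as $\psi$ is a strict supersolution, and \eqref{pattern} follows.

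\medskip\noindent\textbf{Step 4.} Put $\phi(s,t)=e^{ms}v(e^s,t)$ and $\Theta(s)=e^{ms}U(e^s)=\alpha_N(2\cosh s)^{-m}$. Then
\[
\pa_t\phi^p=\pa_s^2\phi-m^2\phi+\phi^p,\qquad\Theta(0)^{p-1}=\tfrac14N(N-2)>m^2 .
\]
Being radial and superharmonic, $v$ is nonincreasing in $r$. So \eqref{growth} shows that $\phi$ is bounded on $\R^2$. With $\mu=e^{(s_1+s_2)/2}$, $r'=e^{s_1}$, and $r=1$, \eqref{pattern} reads
\begin{equation}\label{pattern2}
0<s_1<s_2,\quad\phi(s_1,t)<\phi(s_2,t)\qquad\Longrightarrow\qquad\phi(s_1+s_2,t)\ge\phi(0,t).
\end{equation}
Fix $\vep>0$ with $p\vep^{p-1}\le m^2/2$, and $S\ge1$ with $\Theta(S)<\vep$. We claim that $\phi\le\vep$ on $[S,\infty)$ for all sufficiently negative $t$.

If not, there are $t_k\to-\infty$ and $s_k\to\infty$ with $\phi(s_k,t_k)>\vep$. For each $\ell$ and large $k$, we may apply \eqref{pattern2} with $s_2=s_k$ and every $s_1\in[S,S+\ell]$. Hence $\phi(\cdot,t_k)\ge\Theta(0)-o(1)$ on an interval of length $\ell$, with midpoint $\bar s$ say. The weight $\chi=\frac\theta\pi\operatorname{sech}(\theta(s-\bar s))$ has integral one and satisfies $|\chi''|\le\theta^2\chi$. By Jensen's inequality, $E=\int\phi^p\chi$ obeys
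\[
E'\ge E-(m^2+\theta^2)E^{1/p}.
\]
If $\theta$ is small and then $\ell$ and $k$ are large, we have $E(t_k)^\nu>m^2+\theta^2$. Then $E$ is unbounded, a contradiction. The claim follows.

\medskip\noindent\textbf{Step 5.} Let $0<\tau<1$. For very negative $t$ we have $\phi(S,t)<\Theta(S-\tau)$. On $(S,\infty)$, apply Kato's inequality to $\phi$ and the stationary solution $\Theta(\cdot-\tau)$, with the weight $e^{-ms/2}$. By Step 4, $w=(\phi^p-\Theta(\cdot-\tau)^p)_+$ satisfies
\[
\frac d{dt}\int_S^\infty we^{-ms/2}\le\Big(1-\frac{3m^2}{4p\vep^{p-1}}\Big)\int_S^\infty we^{-ms/2}\le-\frac12\int_S^\infty we^{-ms/2}.
\]
As in (b), $w=0$ for very negative $t$. Thus $F\le e^{m\tau}$ for $r\ge e^S$ and such $t$. With Step 2, this shows that $F\to1$ uniformly on $\R^N$ as $t\to-\infty$.

Now let $B=B_\mu(0)$ with $\mu>1$. Uniform convergence of $F$, together with $C^1$-convergence near $\pa B$, gives $v^B\le v$ in $B$ for very negative $t$. Since $e^{-t/p}F$ is nonincreasing, $v^B$ is bounded on bounded time intervals. So \eqref{kato} also holds with $v$ and $v^B$ exchanged, and $v^B\le v$ at all times. Letting $\mu\downarrow1$ gives $F(1/r,t)\le F(r,t)$ for $r<1$. Since $F$ is nondecreasing in $r$, it is constant in space, and it is given by \eqref{ampl}. \qed

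\section{Bubble-like functions and their drift}\label{s:bubble}
In this section $o(1)$ refers to $\delta\to0$ and is uniform in $\xi\in M$.

\subsection{Setting of the problem}
We equip the set of parameters $a=(\delta,\xi)\in(0,1)\times M$ with the metric $\delta^{-2}(d\delta^2+g)$ and denote its distance by $\sd$. Let $\pa_0=\delta\pa_\delta,\pa_1,\dots,\pa_N$ be an orthonormal frame for it. Along a path of parameters, we move the directions in $TM$ by parallel transport.

Fix a smooth function $\mathsf D$ on $M\times M$ that equals $d_g^2$ near the diagonal and is positive off it. Set
\[
\jb x_a=\big(1+\mathsf D(x,\xi)/\delta^2\big)^{1/2},\quad U_a=\alpha_N\delta^{-m}\jb x_a^{-2m},\quad V_a=G(U_a^p),\quad Z_{a,k}=G\big(\pa_k(V_a^p)\big).
\]
The bounds on the kernel of $G$ give
\begin{equation}\label{conv}
G(U_a^p)\simeq G(U_a^p\jb x_a)\simeq U_a .
\end{equation}
So $V_a$, $Z_{a,k}$, and their first derivatives in $a$ are $O(U_a)$.

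We say that something holds \emph{on the core} if it holds uniformly on $\{\jb x_a\le R\}$ for each fixed $R$. We shall often use the following consequence of \eqref{conv}:
\begin{equation}\label{core}
\begin{gathered}
\text{if }|f|\lesssim U_a^p\text{ on }M\text{ and }f=o(U_a^p)\text{ on the core,}\\
\text{then }|f|\le o(1)U_a^p\jb x_a\text{ and }Gf=o(U_a)\text{ uniformly on }M.
\end{gathered}
\end{equation}
After rescaling at $a$, the functions $V_a$ and $\pa_kV_a$ converge locally smoothly to $U$ and $Z^k$. Hence \eqref{core} gives $Z_{a,k}=\pa_kV_a+o(U_a)$ on $M$. Furthermore, there is $R_0$ such that
\begin{equation}\label{Zpos}
Z_{a,0}\gtrsim U_a\qquad\text{where }\jb x_a\ge R_0 .
\end{equation}
To see this, note that $\pa_0(U_a^p)\ge0$ outside $B_\delta(\xi)$. Since $p\int U^{p-1}Z^0=m\int U^p>0$, its integral over $B_{R\delta}(\xi)$ is at least $c\delta^m$ for a fixed large $R$. If $R_0\gg R$, then $G(x,\cdot)/G(x,\xi)$ is close to $1$ on this ball. So $\pa_0V_a(x)\gtrsim\delta^mG(x,\xi)$, which gives \eqref{Zpos}.

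\begin{prop}\label{LS}
For small $\delta$, there are $W_a\in C^\infty(M)$ and $c(a)\in\R^{N+1}$ such that
\begin{equation}\label{Weq}
LW_a=W_a^p-\sum_{k=0}^Nc_k(a)LZ_{a,k},\qquad\int_M(W_a^p-V_a^p)Z_{a,k}=0\quad(0\le k\le N),
\end{equation}
and $\|W_a/V_a-1\|_\infty+|c(a)|=o(1)$. If $\sd(a,b)\le1$, then
\begin{equation}\label{Lip}
\|(W_a-W_b)/U_a\|_\infty+\big||c(a)|-|c(b)|\big|\lesssim\sd(a,b).
\end{equation}
\end{prop}
\begin{proof}
Drop the index $a$ and write $W=V(1+\vph)$. We look for a zero of the map
\[
\mathcal F(\vph,c)=\Big(V^{-1}\Big[W-G(W^p)+\sum c_kZ_k\Big],\ \Big(\int(W^p-V^p)Z_k\Big)_k\Big)
\]
in $C(M)\times\R^{N+1}$. On $\{\|\vph\|_\infty+|c|\le\frac12\}$, this map is uniformly bounded in $C^2$ and uniformly Lipschitz in $a$. By \eqref{core}, $\mathcal F(0,0)=o(1)$. The differential at the origin is a compact perturbation of the identity. By the inverse function theorem, it suffices to bound this differential uniformly from below.

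Suppose that, along a sequence with $\delta\to0$, we have $\|\vph\|_\infty+|c|=1$ and
\[
V\vph=G(pV^p\vph)-\sum c_kZ_k+o(V),\qquad\int V^p\vph Z_k=o(1).
\]
The rescalings of $V\vph$ converge locally uniformly to some $\psi=O(U)$ with
\[
-\Delta\psi-pU^{p-1}\psi=-pU^{p-1}\sum\bar c_kZ^k,\qquad\int U^{p-1}\psi Z^k=0,
\]
where $\bar c=\lim c$. Testing with $Z^k$ gives $\bar c=0$, and then $\psi=0$. By \eqref{core}, $\|\vph\|_\infty\to0$, a contradiction.
\end{proof}

A flow near $W_a$ should move with velocity $c(a)$ in the parameter space. The main result of this section says that this drift points toward larger scales. Let $\xi_*$ be a point at which $\Weyl_g$ vanishes to order $\omega$.

\begin{prop}\label{force}
Under Assumption \ref{assum}, for small $\delta$ we have $c_0(a)\gtrsim|c(a)|\gtrsim\Phi(\delta)$. If $d_g(\xi,\xi_*)\le10\delta$, then also $|c(a)|\lesssim\Phi(\delta)$.
\end{prop}

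\subsection{Proof of Proposition \ref{force}}\label{ss:force}
We first state the two results that we quote. Let $d=\lfloor m\rfloor$. Put $\theta_j=1$ if $j=m$, and $\theta_j=0$ otherwise. Let $\cV_j$ be the space of symmetric matrices $H$ of homogeneous polynomials of degree $j$ with $\operatorname{tr}H=0$ and $H(y)y=0$. For any symmetric matrix function with these last two properties, the divergence theorem shows that $\pa\pa H:=\pa_i\pa_lH_{il}$ is orthogonal to $1,y_1,\dots,y_N$ on each sphere about the origin.

For $H=\sum_{j=2}^dH^{(j)}$ with $H^{(j)}\in\cV_j$, let $z_H$ be the decaying solution of
\[
\Delta z+pU^{p-1}z=\kappa_N(\pa\pa H)U,\qquad z(0)=0,\quad\nabla z(0)=0 .
\]
It exists and satisfies $|\nabla^lz_H|\lesssim\sum_j|H^{(j)}|(1+|y|)^{j-l}U$; see \cite[Section 4]{KMS}. Define
\[
I_R(H)=\int_{B_R}\Big(\frac14|\nabla H|^2-\frac12|\operatorname{div}H|^2\Big)UZ^0-\sum_{j=2}^dj\int_{B_R}(\pa\pa H^{(j)})\,Uz_H .
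\]
As $R\to\infty$, all coefficients of this quadratic form converge, except that for even $N$ its block on $\cV_m$ is a fixed form times $\log R$, plus $O(1)$.

\begin{thmx}[{\cite[Appendix A]{KMS}; see also \cite[Section 4]{BM2}}]\label{KMSthm}
Let $6\le N\le24$. The limit of $I_R$ on $\bigoplus_{2\le j<m}\cV_j$ is positive definite, and for even $N$ so is the coefficient of $\log R$ on $\cV_m$. Equivalently, $I_R(H)\gtrsim\sum_j|H^{(j)}|^2(\log R)^{\theta_j}$ for all large $R$.
\end{thmx}

\begin{thmx}[Positive mass theorem]\label{PMT}
A complete scalar-flat manifold with one end, which is asymptotically flat of order greater than $m$, has positive ADM mass unless it is isometric to $\R^N$.
\end{thmx}
For Theorem \ref{PMT}, see \cite{SY1,SY2,W,LP} in low dimensions and in the conformally flat and spin cases, and \cite{SY3,BHHSZ,BW} in higher dimensions.

To prove the proposition, it is enough to consider an arbitrary sequence of parameters with $\delta\to0$ and to obtain the estimates along a subsequence.

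\medskip\noindent\textbf{Step 1.} We choose coordinates. Let $\xi'$ be a maximum point of $W=W_a$, and define $\lambda$ by $W(\xi')=\alpha_N\lambda^{-m}$. Then $\sd(a,(\lambda,\xi'))\to0$.

We use conformal normal coordinates $x\in B_{r_0}$ at $\xi'$, with bounds uniform in $\xi'$; see \cite{LP,Gu} and \cite[Section 2]{HJWXZ}. Thus $\hat g=\Lambda^{p-1}g=\exp h$, where
\[
\Lambda(\xi')=1,\qquad\nabla\Lambda(\xi')=0,\qquad\operatorname{tr}h=0,\qquad h(x)x=0,\qquad h=O(|x|^2).
\]
Let $H=\sum_{j=2}^dH^{(j)}$ be the Taylor polynomial of $h$ of degree $d$. It is zero if $N\le5$. We may assume that $\xi'$, $\hat g$, $h$, and $H$ converge to $\xi_\infty$, $\hat g_\infty$, $h_\infty$, and $H_\infty$.

Put $v(y)=\lambda^m(W/\Lambda)(\lambda y)$, $h_\lambda=h(\lambda\,\cdot)$, $H_\lambda=H(\lambda\,\cdot)$, and $r=(1+|y|^2)^{1/2}$. Let $R_\lambda$ be the scalar curvature of $\exp h_\lambda$. We write $f=O_*(w)$ if $|\nabla^lf|\lesssim wr^{-l}$ for the finitely many $l$ that are needed. Equation \eqref{Weq} becomes
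\begin{equation}\label{veq}
-\Delta v-v^p=\cP v-\sum c_kf_k,\qquad\cP=\operatorname{div}\big((e^{-h_\lambda}-I)\nabla\,\cdot\,\big)-\kappa_NR_\lambda,
\end{equation}
where $f_k=O_*(U^p)$ and $f_k\to pU^{p-1}Z^k$ locally. We have $v\simeq U$, $v\to U$ locally, $v(0)=U(0)$, and $\nabla v(0)=0$. Schauder estimates on balls of radius comparable to $r$ give $v=O_*(U)$. We decrease $r_0$ whenever such estimates are used.

Define
\begin{gather*}
\Psi=\lambda^{N-2}+\sum_j|H^{(j)}|^2\lambda^{2j}|\log\lambda|^{\theta_j},\qquad d\mu=U^2r^{-2}dy,\\
\eta=\sum_j|H^{(j)}|(\lambda r)^j+(\lambda r)^{m+\frac14},\qquad\eta_1=(\lambda r)^{\frac18}\eta+(\lambda r)^{m+\frac14}.
\end{gather*}
Then $h_\lambda=O_*(\eta)$, $h_\lambda-H_\lambda=O_*(\eta_1)$, and $\eta^2\lesssim\eta_1$. Also $\Psi\lesssim\eta_1(0)$. All powers of $r$ in $\eta$ and $\eta_1$ lie in $[\frac34,m+\frac38]\subset(0,N-2)$.

Let $R=\varrho/\lambda$ with $\varrho\le r_0$ fixed. Direct integration and the Cauchy--Schwarz inequality give
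\begin{equation}\label{ints}
\int_{B_R}\eta\,d\mu\lesssim\eta(0),\qquad\int_{B_R}\eta^2d\mu\lesssim\Psi,\qquad\int_{B_R}\eta\eta_1\,d\mu\lesssim\varrho^{1/8}\Psi,
\end{equation}
with constants independent of $\varrho$. The standard expansion of the scalar curvature \cite[Section 4]{KMS} reads
\begin{equation}\label{scal}
R_\lambda=\pa\pa h_\lambda-\operatorname{div}(H_\lambda\operatorname{div}H_\lambda)+\tfrac12|\operatorname{div}H_\lambda|^2-\tfrac14|\nabla H_\lambda|^2+O(\eta\eta_1r^{-2}).
\end{equation}
If $\zeta$ is radial, then $(e^{-h_\lambda}-I)y=0$ implies
\begin{equation}\label{radial}
\cP\zeta=-\kappa_NR_\lambda\zeta,\qquad\int_{B_R}\zeta\,\cP f=-\kappa_N\int_{B_R}R_\lambda\zeta f\quad\text{for all }f.
\end{equation}

\medskip\noindent\textbf{Step 2.} We show that $|c|\lesssim\Psi$. Multiplying \eqref{veq} by $\cD_kv$ gives the Pohozaev identities
\begin{equation}\label{poh}
\mathfrak a\,c_k+o(|c|)=\int_{B_R}\cP v\,\cD_kv-P_k .
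\end{equation}
The boundary terms satisfy $|P_k|\lesssim R^{2-N}$, and
\[
P_0=P(R,v)+O(R^{-N}),\qquad P(R,v):=\int_{\pa B_R}\Big(mv\,\pa_nv+R(\pa_nv)^2-\frac R2|\nabla v|^2\Big).
\]
Take $\varrho=r_0$. By \eqref{poh} and \eqref{ints}, $|c|\lesssim\eta(0)$.

The function $\vph=v-U$ satisfies
\[
(\Delta+q)\vph=-\cP v+\sum c_kf_k=O_*(\eta Ur^{-2}),\qquad q=p\int_0^1(U+s\vph)^{p-1}ds .
\]
Lemma \ref{linear} and Schauder estimates yield $\vph=O_*(\eta U)$. Therefore
\[
\int_{B_R}\cP v\,\cD_kv=-\kappa_N\int_{B_R}(\pa\pa h_\lambda)UZ^k+O\Big(\int_{B_R}\eta^2d\mu\Big).
\]
The first integral on the right vanishes, so \eqref{poh} gives $|c|\lesssim\Psi$.

\medskip\noindent\textbf{Step 3.} We expand \eqref{poh} for $k=0$. Let $z=z_{H_\lambda}=O_*(\eta U)$. Then
\[
(\Delta+q)(\vph-z)=\kappa_N(R_\lambda-\pa\pa H_\lambda)U-\cP\vph-(q-pU^{p-1})z+\sum c_kf_k=O_*(\eta_1Ur^{-2}).
\]
By Lemma \ref{linear}, $\vph=z+O_*(\eta_1U)$. Using \eqref{radial} and \eqref{ints}, we get
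\[
\int_{B_R}\cP v\,\cD_0v=-\kappa_N\int_{B_R}R_\lambda UZ^0-\kappa_N\int_{B_R}(\pa\pa H_\lambda)(U\cD_0z+zZ^0)+O(\varrho^{1/8}\Psi).
\]
Insert \eqref{scal} in the first integral on the right. Its first two terms integrate to zero against radial functions. In the second integral, $U\cD_0z+zZ^0=-(2m+y\cdot\nabla)(Uz)$. We integrate by parts, using that $\pa\pa H^{(j)}$ is homogeneous of degree $j-2$. For fixed $\varrho$, the boundary term is $O(\lambda^{N-2}|H|^2)=o(\Psi)$. Hence
\[
\int_{B_R}\cP v\,\cD_0v=\kappa_NI_R(H_\lambda)+O(\varrho^{1/8}\Psi)+o(\Psi).
\]
Let $\Gamma$ be the Green's function of the conformal Laplacian of $\hat g_\infty$ with pole $\xi_\infty$, normalized by $|x|^{N-2}\Gamma\to1$. Applying $G$ to \eqref{Weq} shows that $\lambda^{-m}W/\Lambda\to\alpha_N\Gamma$ in $C^1$ away from $\xi_\infty$. Thus
\begin{equation}\label{c0}
\mathfrak a\,c_0=\kappa_NI_R(H_\lambda)-\alpha_N^2P(\varrho,\Gamma)\lambda^{N-2}+O(\varrho^{1/8}\Psi)+o(\Psi).
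\end{equation}

\medskip\noindent\textbf{Step 4.} We claim that, for small $\lambda$,
\begin{equation}\label{coer}
I_R(H_\lambda)\gtrsim\Psi-\lambda^{N-2},
\end{equation}
with a constant independent of $\varrho$. If $N\le5$ or $\Weyl_g\equiv0$, then $H=0$ (see Lemma \ref{weyl}) and there is nothing to prove. If $6\le N\le24$, this is Theorem \ref{KMSthm}. Suppose that $N\ge25$ and $\omega=0$. Then $|H^{(2)}|\simeq1$ and $\Psi\simeq\lambda^4$. Since the Ricci tensor of $\hat g$ vanishes at $\xi'$, we have $\operatorname{div}H^{(2)}=0$. So
\[
I_R(H_\lambda)=\frac{\lambda^4}4\int_{\R^N}|\nabla H^{(2)}|^2UZ^0+o(\lambda^4),
\]
and \eqref{coer} follows from $\int|y|^2UZ^0=2\int|y|^2U^2>0$.

If $H_\infty\ne0$, then $\lambda^{N-2}=o(\Psi)$. If $H_\infty=0$, then $P(\varrho,\Gamma)$ has a negative limit as $\varrho\to0$, by Lemma \ref{mass}. In both cases, \eqref{c0} and \eqref{coer} with a small fixed $\varrho$ give $c_0\gtrsim\Psi$. With Step 2, we obtain $c_0\simeq|c|\simeq\Psi$.

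It remains to compare $\Psi$ with $\Phi(\lambda)\simeq\Phi(\delta)$. If $\omega+2>m$, then $\Phi(\lambda)=\lambda^{N-2}\le\Psi$. If $\omega+2\le m$, then $\sum_{i\le\omega}|\nabla^i\Weyl_g|\gtrsim1$ on $M$. Lemma \ref{weyl} gives $\sum_{j\le\omega+2}|H^{(j)}|\gtrsim1$, and again $\Psi\gtrsim\Phi(\lambda)$. Finally, if $d_g(\xi',\xi_*)\lesssim\lambda$, then Taylor's theorem and Lemma \ref{weyl} give $\lambda^j|H^{(j)}|\lesssim\lambda^{\min\{\omega+2,\,d+1\}}$ for all $j$. Together with $|H^{(j)}|\lesssim1$, this yields $\Psi\lesssim\Phi(\lambda)$ in each of the three cases of \eqref{T}. \qed

\section{The a priori estimate}\label{s:main}
From now on Assumption \ref{assum} is in force. In Subsections \ref{ss:track} and \ref{ss:mod}, $o(1)$ denotes a quantity that tends to zero with $\vep$, uniformly over all flows and all time intervals.

\subsection{Setting of the problem}\label{ss:track}
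A normalized flow $u$ is \emph{$\vep$-close to $b=(\delta,\xi)$ at time $t_0$} if $\delta\le\vep^2$, $t_0\ge1/\vep$, and the rescaling $v$ of $u$ at $(b,t_0)$ satisfies
\[
|v(y,t)/U(y)-1|\le\vep\qquad\text{for }|y|\le1/\vep,\ |t|\le1/\vep .
\]
Nothing is assumed about $u$ away from the bubble. However, Lemma \ref{basic}(4), summed over dyadic annuli, gives for every $b$
\begin{equation}\label{tail}
\int_Mu^pU_b\lesssim1,\qquad\int_{\{\jb x_b\ge R\}}u^pU_b\lesssim R^{-m}.
\end{equation}
So $\vep$-closeness implies $\int|u(t)^p-V_b^p|U_b=o(1)$ for $|t-t_0|\le1/\vep$. Consider the conditions
\begin{equation}\label{orth}
\int_M\big(u(t)^p-V_a^p\big)Z_{a,k}=0\qquad(0\le k\le N).
\end{equation}
The left side is $o(1)$ at $a=b$, and its differential in $a$ is $-\mathfrak aI+o(1)+O(\sd(a,b))$. Hence, for small $\vep$, \eqref{orth} has exactly one solution $a(t)$ within a fixed distance $\sd_0$ of $b$. This solution is $C^1$ in $t$, and $\sd(a(t),b)=o(1)$. If $|t-t_0|$ is bounded, then $u$ is $o(1)$-close to $a(t)$ at time $t$.

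An \emph{$\vep$-track} is a continuous path $a(t)=(\delta(t),\xi(t))$, $t\in[t_1,t_2]$, that solves \eqref{orth} and is such that $u$ is $\vep$-close to $a(t)$ at each time $t$. The local uniqueness just noted gives the following criterion for any fixed small $\vep$.

\smallskip
\noindent(E) \emph{Consider a sequence of $\vep$-tracks with endpoints $t_n\to\infty$ and scales $\delta(t_n)\to0$. If the rescalings at $(a(t_n),t_n)$ converge to a stationary bubble, then for large $n$ the tracks extend past $t_n$ as $\vep$-tracks.}

\smallskip
\noindent Indeed, $u_n$ is then $\vep_n$-close, with $\vep_n\to0$, to a parameter within distance $\sd_0$ of $a(t_n)$.

\subsection{Stability along a track}\label{ss:mod}
For a parameter $b$, set
\begin{gather*}
\rho_b=u-W_b,\qquad w_b=u^p-W_b^p,\qquad\cN_b=w_b-pW_b^{p-1}\rho_b,\\
e_b(t)=\int_M|w_b|U_b,\qquad\sigma_b(t)=\int_M\cN_bU_b+|c(b)| .
\end{gather*}
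Convexity gives $\cN_b\ge0$. Moreover $W_b^{p-1}|\rho_b|\le|w_b|$, so $\cN_b\lesssim|w_b|$. By \eqref{flow} and \eqref{Weq}, for fixed $b$,
\begin{equation}\label{weq}
\pa_tw_b=-L\rho_b+w_b+\sum c_k(b)LZ_{b,k}.
\end{equation}
By \eqref{Lip} and \eqref{tail}, $e_b(t)$ and $\sigma_b(t)$ are uniformly Lipschitz in $b$. Along a track we write $e(t)=e_{a(t)}(t)$ and $\sigma(t)=\sigma_{a(t)}(t)$. Both are $o(1)$.

\begin{prop}\label{mod}
If $\vep$ is small, every $\vep$-track satisfies $|\dot a|\lesssim\sigma+o(1)e$ and
\begin{equation}\label{stab}
\int_{t_1}^{t_2}e\lesssim\int_{t_1}^{t_2}\sigma+o(1),\qquad\int_{t_1}^{t_2}\sigma\lesssim\log\frac{\delta(t_2)}{\delta(t_1)}+o(1).
\end{equation}
Consequently,
\begin{equation}\label{law}
\frac1{\Phi(\delta(t_2))}+t_2-t_1\lesssim\frac1{\Phi(\delta(t_1))}.
\end{equation}
\end{prop}
\begin{proof}
For each fixed $T$, the path extends to $[t_1-T,t_2+T]$ as an $o(1)$-track. We use this extension without comment.

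\medskip\noindent\textbf{Step 1.} We derive the equations of motion. We have $LZ_{b,k}=pV_b^{p-1}\pa_kV_b=pW_b^{p-1}Z_{b,k}+o(U_b^p)$ uniformly on $M$. Testing \eqref{weq} with $Z_{b,k}$ therefore gives
\begin{equation}\label{test}
\int\pa_tw_b\,Z_{b,k}=\mathfrak a\,c_k(b)+\int\cN_bZ_{b,k}+o(1)\big(e_b+|c(b)|\big).
\end{equation}
For $b=a(t)$, differentiating \eqref{orth} shows that the left side equals $\mathfrak a\,\dot a_k+o(|\dot a|)$. So $|\dot a|\lesssim\sigma+o(1)e$.

On the core, $u/W_b=1+o(1)$, so $\cN_b=o(|w_b|)$. Where $\jb x_b\ge R_0$, we use $\cN_b\ge0$ and \eqref{Zpos}. Since $c_0\gtrsim|c|$ by Proposition \ref{force}, we obtain a constant $c_*>0$ such that
\begin{equation}\label{ode}
(\log\delta)'\ge c_*\sigma-o(1)e .
\end{equation}

\medskip\noindent\textbf{Step 2.} We claim that there are $T\ge4$ and $C$ such that, for small $\vep$,
\begin{equation}\label{window}
e_b(t_0)\le\frac1{8T}\int_Ie_b+C\int_I\sigma_b,\qquad\text{where }b=a(t_0),\quad I=[t_0-T,t_0+T].
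\end{equation}
Kato's inequality and \eqref{weq} give $\pa_t|w_b|\le-L|\rho_b|+|w_b|+C|c(b)|U_b^p$. Test this with $G(U_b^p\jb x_b)$ and use \eqref{conv}. For $s<t$ we get
\begin{equation}\label{kato2}
e_b(t)+\int_s^t\!\!\int_M|\rho_b|U_b^p\jb x_b\lesssim e_b(s)+\int_s^t\big(e_b+|c(b)|\big).
\end{equation}

Fix $T$, and suppose that \eqref{window} fails along a sequence with $\vep\to0$ and $C\to\infty$. Translate $t_0$ to $0$ and put $E=\int_Ie_b$. Then $e_b(0)>E/(8T)$ and $\int_I\sigma_b=o(e_b(0))$. Average \eqref{kato2} over $s\in[-T,1-T]$. This gives first $e_b(0)\lesssim E$, hence $\int_I\sigma_b=o(E)$, and then
\[
\int_{1-T}^T\int_M|\rho_b|U_b^p\jb x_b\lesssim E .
\]
Since $|w_b|\le\cN_b+pW_b^{p-1}|\rho_b|$, no mass escapes from the core:
\begin{equation}\label{tight}
\int_{1-T}^T\int_{\{\jb x_b\ge R\}}|w_b|U_b\lesssim\big(R^{-1}+o(1)\big)E .
\end{equation}

On the core, the rescalings of $u$ and $W_b$ converge smoothly to $U$. There \eqref{weq} is a linear, uniformly parabolic equation for $w_b$, with smoothly convergent coefficients and a source of size $o(E)$. By interior estimates, the rescalings of $\rho_b/E$ converge locally smoothly on $\R^N\times(-T,T)$ to a function $Uf$. Those of $w_b/E$, taken with the factor $\delta^{mp}$, converge to $pU^pf$. Also $\|f\|_{L^1(\mathcal S\times I)}\lesssim1$.

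Let $\zeta$ be an eigenfunction of $1-\Delta_{\mathcal S}$ with eigenvalue $\lambda$, and put $f_\zeta(t)=\int_{\mathcal S}f\zeta$. Define $\tilde\zeta(\exp_\xi(\delta y))=\zeta(y)$ on a fixed ball about $\xi$, and $\tilde\zeta=0$ elsewhere. The function $G(U_b^p\tilde\zeta)$ is $O(U_b)$, and its rescalings converge to $U\zeta/\lambda$. Test \eqref{weq} with it and pass to the limit using \eqref{tight}. We obtain
\[
f_\zeta'=(1-\lambda/p)f_\zeta\qquad\text{on }(1-T,T).
\]
By \eqref{orth} and \eqref{Weq}, $\int w_b(0)Z_{b,k}=0$. Then \eqref{test} gives $\int w_b(t)Z_{b,k}=o(E)$ on $I$, so $f_\zeta=0$ when $\lambda=p$.

The mode $\lambda=1$ grows like $e^{\nu t}$, and we bound it by its values near $t=T$. The modes $\lambda>p$ decay, and we bound them by their values near $t=1-T$. Summing over the spherical harmonics gives $\|f(t)\|_{L^1(\mathcal S)}\lesssim e^{-cT}$ for $t\in[-1,0]$, with constants independent of $T$. By \eqref{tight}, and by \eqref{kato2} averaged over $s\in[-1,0]$,
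\[
e_b(0)\lesssim\int_{-1}^0e_b+|c(b)|\lesssim\big(e^{-cT}+o(1)\big)E .
\]
For large $T$ this contradicts $e_b(0)>E/(8T)$. So \eqref{window} holds.

\medskip\noindent\textbf{Step 3.} For $t\in I$, Step 1 gives $\sd(a(t),b)\lesssim\int_I(\sigma+o(1)e)$. By the Lipschitz dependence on $b$, \eqref{window} implies
\[
e(t_0)\le\frac1{4T}\int_Ie+C\int_I\sigma .
\]
Integrate over $t_0\in[t_1,t_2]$. The two end intervals of length $T$ contribute $o(1)$, and we get the first inequality in \eqref{stab}. Inserting it into the integral of \eqref{ode} gives the second.

Finally, let $\Xi(t)=\int_{t_1}^t\Phi(\delta)$. By Proposition \ref{force}, $\sigma\gtrsim\Phi(\delta)$. So \eqref{stab} on $[t_1,t]$ gives $\delta(t)\gtrsim\delta(t_1)e^{c\,\Xi(t)}$. By \eqref{Tgrowth}, with another $c>0$,
\[
\Phi(\delta(t_1))\lesssim\Phi(\delta(t))e^{-c\,\Xi(t)}=\Xi'(t)e^{-c\,\Xi(t)}.
\]
Evaluating at $t_2$ bounds the first term in \eqref{law}. Integrating over $[t_1,t_2]$ bounds the second.
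\end{proof}

\subsection{Proof of Theorem \ref{main}}
Fix $\vep$ so small that (E) and Proposition \ref{mod} hold. Put $\mathcal G(t)=\cT(\cM(t))+t$. If the theorem is false, there is a sequence of normalized flows and times $t_2$ with
\begin{equation}\label{contra}
\cM(t_2)\to\infty\qquad\text{and}\qquad\mathcal G(t_2)/\mathcal G(0)\to\infty .
\end{equation}
Replacing $t_2$ by a maximum point of $\mathcal G$ on $[0,t_2]$ decreases neither $\mathcal G(t_2)$ nor $\cM(t_2)$. So we may assume that
\begin{equation}\label{extremal}
\cT(\cM(t))\le\cT(\cM(t_2))+t_2-t\qquad\text{for }0\le t\le t_2 .
\end{equation}
By Lemma \ref{basic}(1) and \eqref{contra}, $t_2\to\infty$.

Rescale at a maximum point of $u(t_2)$ with the scale $\cM(t_2)^{-1/m}$. By \eqref{extremal} and \eqref{Tgrowth}, Lemma \ref{blowup} applies, and the limit satisfies $v\le1=v(0,0)$ for $t\le0$. By Theorem \ref{liou}, $v$ is a stationary bubble, since $\beta>0$ would make $v(0,t)$ strictly decreasing for $t\le0$. Hence there is an $\vep$-track ending at $t_2$, with $\delta(t_2)^{-m}\simeq\cM(t_2)$.

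Let $[t_1,t_2]$ be the largest interval on which this track exists. The interval is closed because $\dot a$ is bounded and $\vep$-closeness is a closed condition. By \eqref{law},
\begin{equation}\label{back}
\cT(\cM(t_2))+t_2-t_1\lesssim\cT\big(\delta(t_1)^{-m}\big).
\end{equation}
In particular $\delta(t_1)\to0$.

We claim that $t_1$ stays bounded. Suppose that $t_1\to\infty$. By \eqref{extremal} and \eqref{back},
\[
\cT(\cM(t_1-s))\lesssim\cT\big(\delta(t_1)^{-m}\big)+s\qquad\text{for }0\le s\le t_1 .
\]
So Lemma \ref{blowup} applies at $(a(t_1),t_1)$, and the limit has the form given in Theorem \ref{liou}. It does not vanish at any time $s>0$. Indeed, if $t_1+s\le t_2$, then $u$ is $\vep$-close at that time to $a(t_1+s)$, which is at bounded distance from $a(t_1)$. If $t_1+s>t_2$, then $a(t_2)$ is at bounded distance from $a(t_1)$, and the limit at $t_2$ is stationary. Therefore $\beta=0$. By (E), the track extends to times before $t_1$, a contradiction.

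Since $t_1$ is bounded, Lemma \ref{basic}(1) gives $\delta(t_1)^{-m}\lesssim\cM(t_1)\lesssim\cM(0)$. Then \eqref{back} yields $\mathcal G(t_2)\lesssim\mathcal G(0)$, contrary to \eqref{contra}. \qed

\section{Optimality of the results}\label{s:opt}
We prove Theorem \ref{opt}. Let $a_0=(\delta_0,\xi_*)$ with $\delta_0=A^{-1/m}\to0$, and let $u$ be a normalized flow with $u(0)=\lambda W_{a_0}$ for some $\lambda>0$.

\medskip\noindent\textbf{Step 1.} By \eqref{Weq}, $|LW_{a_0}/W_{a_0}^p-1|\le\theta$ with $\theta\to0$. Let $B_\pm$ solve $(B_\pm^p)'=B_\pm^p-(1\mp\theta)B_\pm$ with $B_\pm(0)=\lambda$. By comparison, $B_-W_{a_0}\le u\le B_+W_{a_0}$. Since $u$ neither vanishes nor has unbounded volume, $|\lambda^{p-1}-1|\le\theta$. So $u/W_{a_0}\to1$ uniformly on $M\times[0,T]$ for every $T$.

Let $\psi=K\,G(U_{a_0}^p\jb x_{a_0})$, where $K$ is fixed so that $\psi\ge2u(0)$ and $\psi\ge3U_b$ whenever $\sd(b,a_0)\le1$. By \eqref{conv}, there is a fixed $R_1$ such that $L\psi\ge\psi^p$ where $\jb x_{a_0}\ge R_1$.

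Fix a small $\vep$ and put $t_1=1/\vep$. For small $\delta_0$, an $\vep$-track starts at $t_1$, with $\sd(a(t_1),a_0)\to0$. Let $[t_1,t_2]$ be the largest interval on which it exists and satisfies $\sd(a(t),a_0)\le1$. We allow $t_2=\infty$, and in any case $t_2\to\infty$. For $t\le t_2$ we have $u\le\psi$ where $\jb x_{a_0}\le R_1$, and hence on all of $M$ by comparison. In particular, $\cM(t)\simeq A$ on $[0,t_2]$. It remains to show that $t_2\gtrsim\cT(A)$, and we may assume that $t_2$ is finite.

\medskip\noindent\textbf{Step 2.} We claim that $\sd(a(t_2),a_0)=1$ for small $\delta_0$. Lemma \ref{blowup} and Theorem \ref{liou} apply at $(a(t_2),t_2)$. Since $e^{s/p}\psi$ is a supersolution, $u(t_2+s)\le e^{s/p}\psi$. If the limit vanished at some time $s$, dominated convergence would give $\|u(t_2+s)\|_{p+1}\to0$, contrary to Lemma \ref{basic}(3). So the limit is stationary. By (E) the track extends past $t_2$, and the claim follows from the maximality of $t_2$.

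\medskip\noindent\textbf{Step 3.} We bound the speed of the track, with $o(1)$ as in Subsection \ref{ss:mod}. Let $t_0\in[t_1,t_2]$ and $b=a(t_0)$. On $[t_0,t_0+1]$ we have $u\lesssim U_b$. So $\cN_b\lesssim U_b^{p-1}|\rho_b|$ on $M$, and $\cN_b=o(U_b^{p-1}|\rho_b|)$ on the core. Thus $\cN_bU_b\le o(1)|\rho_b|U_b^p\jb x_b$. By \eqref{kato2} and Gronwall's inequality,
\[
\int_{t_0}^{t_0+1}\sigma_b\lesssim|c(b)|+o(1)e(t_0).
\]
Also $\sigma(t)\le\sigma_b(t)+C\int_{t_0}^t(\sigma+o(1)e)$, and $|c(b)|\lesssim\Phi(\delta_0)$ by Proposition \ref{force}. Gronwall's inequality now gives
\[
\int_{t_0}^{t_0+1}\sigma\lesssim\Phi(\delta_0)+o(1)\Big(e(t_0)+\int_{t_0}^{t_0+1}e\Big).
\]
Integrating in $t_0$ and using Proposition \ref{mod}, we find
\[
\sd(a(t_2),a(t_1))\lesssim\int_{t_1}^{t_2}\sigma+o(1)\lesssim\Phi(\delta_0)\,t_2+o(1).
\]
If $\vep$ was chosen small enough, Step 2 gives $t_2\gtrsim1/\Phi(\delta_0)=\cT(A)$. \qed

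\section{Proof of Corollary \ref{cor}}\label{s:cor}
Lemma \ref{basic}(3) gives $A\gtrsim1$. By Theorem \ref{main} and \eqref{Tgrowth}, $\cM(t)\lesssim A$ for all $t$, and $\cM(t)\le C$ for $t\ge C\cT(A)$. For such $t\ge1$, Lemma \ref{basic}(2) gives $Lu\ge-Cu$. The Green's function of $L+C$ is bounded below by a positive constant, so
\[
\min_Mu\gtrsim\int_M(L+C)u\gtrsim\int_Mu\gtrsim\int_Mu^{p+1}\gtrsim1 .
\]
The equation is now uniformly parabolic. The Krylov--Safonov and Schauder estimates give \eqref{absorb} one unit of time later. This proves (1).

The energy $J(u)=\int(\frac12uLu-\frac1{p+1}u^{p+1})$ satisfies $J'=-\frac1p\int u^{1-p}(Lu-u^p)^2$. On the compact set defined by \eqref{absorb}, $J$ is bounded. On the same set, $-J'$ has a positive lower bound at distance at least $\vep$ from the solutions of \eqref{yam}. This proves (2).

The last assertion follows from (1) and \eqref{change}, because $t\ge Ys$, $\tilde u=u/\|u\|_{p+1}$, and $u(0)\le Q(\tilde u(0))^{m/2}\tilde u(0)$. \qed

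\appendix
\section{Some useful estimates}\label{app}
We keep the notation of Subsection \ref{ss:force}. Variants of these lemmas are standard in the compactness theory; see \cite{LP,Br2,KMS}.

\begin{lemma}\label{linear}
Let $R_n\to\infty$, $0\le q_n\lesssim r^{-4}$, and $q_n\to pU^{p-1}$ locally uniformly. Let $w_n\neq0$ be a finite sum of powers $r^s$, $s\in[\frac34,m+\frac38]$, with nonnegative coefficients. Suppose that
\[
|(\Delta+q_n)\vph_n|\lesssim w_nUr^{-2}\ \text{ in }B_{R_n},\qquad|\vph_n|\lesssim w_nU\ \text{ on }\pa B_{R_n},
\]
and that $\vph_n$ and $\nabla\vph_n$ vanish at $0$. Then $|\vph_n|\lesssim w_nU$ in $B_{R_n}$.
\end{lemma}
\begin{proof}
Let $K_n=\sup|\vph_n|/(w_nU)$. For $0<\tau<N-2$ we have $-\Delta r^{-\tau}\ge\tau(N-2-\tau)r^{-\tau-2}$. So the maximum principle gives $|\vph_n|\lesssim(1+K_nr^{-1/2})w_nU$. If $K_n\to\infty$, the supremum is therefore attained in a fixed ball. Then $\vph_n/(K_nw_n(0))$ converges in $C^1_{\rm loc}$ to a nonzero decaying solution of $\Delta\vph+pU^{p-1}\vph=0$ with $\vph(0)=0$ and $\nabla\vph(0)=0$. No nonzero combination of the $Z^k$ has this property.
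\end{proof}

\begin{lemma}\label{weyl}
Let $N\ge6$, $0\le l\le d-2$, and $0<\lambda\le1$. Uniformly in $\xi'$,
\[
\sum_{j=2}^{l+2}\lambda^j|H^{(j)}|\simeq\sum_{i=0}^l\lambda^{i+2}|\nabla^i\Weyl_g(\xi')| .
\]
\end{lemma}
\begin{proof}
The Weyl tensor of type $(1,3)$ is conformally invariant. Its Taylor term of degree $j-2$ in the coordinates $x$ is the linearized Weyl tensor of $H^{(j)}$, plus products of lower terms of $h$ whose degrees add up to $j$. By induction on $l$, it suffices to show that the linearized Weyl tensor is injective on $\cV_j$.

The linearized curvature of $H\in\cV_j$ satisfies $\dot R(\cdot,x,\cdot,x)=-\frac12j(j+1)H$. Suppose that its Weyl part vanishes. By the Bianchi identity, the linearized Schouten tensor is then $\nabla^2f$ for a homogeneous polynomial $f$ of degree $j$. The condition $\operatorname{tr}H=0$ becomes $|x|^2\Delta f+(N-2)j(j-1)f=0$. The operator $|x|^2\Delta$ has only nonnegative eigenvalues on homogeneous polynomials. So $f=0$, and $H=0$.
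\end{proof}

\begin{lemma}\label{mass}
If $H_\infty=0$, then $\lim_{\varrho\to0}P(\varrho,\Gamma)$ exists and is negative.
\end{lemma}
\begin{proof}
Put $\tau=m+\frac14$. Then $h_\infty=O(|x|^\tau)$, and the scalar curvature $\hat R$ of $\hat g_\infty$ is $O(|x|^{\tau-2})$. The conformal Laplacian of $\hat g_\infty$ maps $\mathsf f=\Gamma-|x|^{2-N}$ to $-\kappa_N\hat R|x|^{2-N}$. Hence $\mathsf f=O(|x|^{\tau+2-N})$, with corresponding bounds on the derivatives.

The spherical means of $\pa\pa h_\infty$ vanish, so those of $\hat R$ are $O(|x|^{2\tau-2})$. The spherical mean $\bar{\mathsf f}$ therefore satisfies $\Delta\bar{\mathsf f}=O(|x|^{2\tau-N})=O(|x|^{-3/2})$. It follows that $\bar{\mathsf f}'(\varrho)=O(\varrho^{-1/2})$, and that $\bar{\mathsf f}$ has a limit $A_0$ at the origin. Expanding the quadratic expression $P$ gives
\[
P(\varrho,\Gamma)=-|\Sp^{N-1}|\big(2m^2\bar{\mathsf f}(\varrho)+m\varrho\,\bar{\mathsf f}'(\varrho)\big)+O(\varrho^{1/2})\longrightarrow-2m^2|\Sp^{N-1}|A_0 .
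\]
The metric $\Gamma^{p-1}\hat g_\infty$ on $M\setminus\{\xi_\infty\}$ is scalar-flat. In the coordinates $x/|x|^2$, its matrix is $(1+|x|^{N-2}\mathsf f)^{p-1}\exp h_\infty$, so it is asymptotically flat of order $\tau>m$. In the integral defining the mass, the quadratic terms tend to zero. The term linear in $h_\infty$ vanishes, because $\operatorname{tr}h_\infty=0$ and $h_\infty(x)x=0$. What remains is a positive multiple of $A_0$. Since $M$ is not conformally the sphere, Theorem \ref{PMT} gives $A_0>0$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BC} Ph. B\'enilan, M. G. Crandall, \emph{Regularizing effects of homogeneous evolution equations}, in: Contributions to Analysis and Geometry, Johns Hopkins Univ. Press, 1981.
\bibitem{BN} H. Berestycki, L. Nirenberg, \emph{On the method of moving planes and the sliding method}, Bol. Soc. Brasil. Mat. 22 (1991).
\bibitem{BHHSZ} Y. Bi, T. Hao, S. He, Y. Shi, J. Zhu, \emph{A proof for the Riemannian positive mass theorem up to dimension 19}, arXiv:2603.02769.
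\bibitem{BE} G. Bianchi, H. Egnell, \emph{A note on the Sobolev inequality}, J. Funct. Anal. 100 (1991).
\bibitem{BDNS} M. Bonforte, J. Dolbeault, B. Nazaret, N. Simonov, \emph{Stability in Gagliardo--Nirenberg--Sobolev inequalities: flows, regularity and the entropy method}, arXiv:2007.03674.
\bibitem{Br1} S. Brendle, \emph{Convergence of the Yamabe flow for arbitrary initial energy}, J. Differential Geom. 69 (2005).
\bibitem{Br2} S. Brendle, \emph{Convergence of the Yamabe flow in dimension 6 and higher}, Invent. Math. 170 (2007).
\bibitem{Br3} S. Brendle, \emph{Blow-up phenomena for the Yamabe equation}, J. Amer. Math. Soc. 21 (2008).
\bibitem{BM} S. Brendle, F. C. Marques, \emph{Blow-up phenomena for the Yamabe equation II}, J. Differential Geom. 81 (2009).
\bibitem{BM2} S. Brendle, F. C. Marques, \emph{Recent progress on the Yamabe problem}, arXiv:1010.4960.
\bibitem{BW} S. Brendle, Y. Wang, \emph{A dimension descent scheme for the positive mass theorem in arbitrary dimension}, arXiv:2604.08473.
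\bibitem{CGS} L. Caffarelli, B. Gidas, J. Spruck, \emph{Asymptotic symmetry and local behavior of semilinear elliptic equations with critical Sobolev growth}, Comm. Pure Appl. Math. 42 (1989).
\bibitem{CCR} A. Carlotto, O. Chodosh, Y. A. Rubinstein, \emph{Slowly converging Yamabe flows}, Geom. Topol. 19 (2015).
\bibitem{CK} H. Chen, S. Kim, \emph{Sharp quantitative stability of the Yamabe problem}, arXiv preprint, April 2024.
\bibitem{CKM} H. Chen, S. Kim, M. Musso, \emph{Soliton resolution and classification for ancient Yamabe flows on the sphere}, arXiv:2612.23179.
\bibitem{CFM} G. Ciraolo, A. Figalli, F. Maggi, \emph{A quantitative analysis of metrics on $\R^n$ with almost constant positive scalar curvature, with applications to fast diffusion flows}, Int. Math. Res. Not. (2018).
\bibitem{DdPS} P. Daskalopoulos, M. del Pino, N. Sesum, \emph{Type II ancient compact solutions to the Yamabe flow}, J. Reine Angew. Math. 738 (2018).
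\bibitem{dPS} M. del Pino, M. S\'aez, \emph{On the extinction profile for solutions of $u_t=\Delta u^{(N-2)/(N+2)}$}, Indiana Univ. Math. J. 50 (2001).
\bibitem{DSW} B. Deng, L. Sun, J. Wei, \emph{Sharp quantitative estimates of Struwe's decomposition}, Duke Math. J. 174 (2025).
\bibitem{DGV} E. DiBenedetto, U. Gianazza, V. Vespri, \emph{Harnack's Inequality for Degenerate and Singular Parabolic Equations}, Springer, 2012.
\bibitem{FG} A. Figalli, F. Glaudo, \emph{On the sharp stability of critical points of the Sobolev inequality}, Arch. Ration. Mech. Anal. 237 (2020).
\bibitem{Gu} M. G\"unther, \emph{Conformal normal coordinates}, Ann. Global Anal. Geom. 11 (1993).
\bibitem{HJWXZ} Z.-C. Han, Q. Jiang, H.-Y. Wang, J. Xiong, L. Zhang, \emph{Isolated singularities of solutions to the Yamabe equation in higher dimensions I}, arXiv:2609.28323.
\bibitem{JX} T. Jin, J. Xiong, \emph{Singular extinction profiles of solutions to some fast diffusion equations}, arXiv:2008.02059.
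\bibitem{Ka} S. Kaplan, \emph{On the growth of solutions of quasi-linear parabolic equations}, Comm. Pure Appl. Math. 16 (1963).
\bibitem{KMS} M. A. Khuri, F. C. Marques, R. M. Schoen, \emph{A compactness theorem for the Yamabe problem}, J. Differential Geom. 81 (2009), 143--196.
\bibitem{KM} S. Kim, M. Musso, \emph{Infinite-time blowing-up solutions to small perturbations of the Yamabe flow}, Adv. Math. 443 (2024).
\bibitem{LP} J. M. Lee, T. H. Parker, \emph{The Yamabe problem}, Bull. Amer. Math. Soc. 17 (1987).
\bibitem{LZ} Y. Y. Li, M. Zhu, \emph{Uniqueness theorems through the method of moving spheres}, Duke Math. J. 80 (1995).
\bibitem{Ma} H. Matano, \emph{Nonincrease of the lap-number of a solution for a one-dimensional semilinear parabolic equation}, J. Fac. Sci. Univ. Tokyo 29 (1982).
\bibitem{SY1} R. Schoen, S.-T. Yau, \emph{On the proof of the positive mass conjecture in general relativity}, Comm. Math. Phys. 65 (1979).
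\bibitem{SY2} R. Schoen, S.-T. Yau, \emph{Conformally flat manifolds, Kleinian groups and scalar curvature}, Invent. Math. 92 (1988).
\bibitem{SY3} R. Schoen, S.-T. Yau, \emph{Positive scalar curvature and minimal hypersurface singularities}, Surv. Differ. Geom. 24 (2022).
\bibitem{SS} H. Schwetlick, M. Struwe, \emph{Convergence of the Yamabe flow for ``large'' energies}, J. Reine Angew. Math. 562 (2003).
\bibitem{St} M. Struwe, \emph{A global compactness result for elliptic boundary value problems involving limiting nonlinearities}, Math. Z. 187 (1984).
\bibitem{W} E. Witten, \emph{A new proof of the positive energy theorem}, Comm. Math. Phys. 80 (1981).
\bibitem{Ye} R. Ye, \emph{Global existence and convergence of Yamabe flow}, J. Differential Geom. 39 (1994).
\end{thebibliography}
\end{document}
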